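# The Gelfand–Dickey hierarchy: long-time asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behavior of the modified Gelfand–Dickey equations on the line, for Lax operators of any order $n$ and every flow of order $m\ge2$ coprime to $n$. Every real solution in the unweighted Sobolev class is asymptotic in $L^2(\mathbb R)$ to a sum of $n-1$ modulated waves with explicit amplitudes. No smallness, rate of spatial decay, genericity, or spectral condition is assumed. As a consequence, we obtain explicit asymptotics, phases included, for all Gelfand–Dickey equations of this type with disconjugate Schwartz class data. The proof replaces the $n\times n$ Riemann–Hilbert problem by a scalar real-linear one and uses no contour deformation.

**AMS Subject Classification (2020):** 35B40, 35Q15, 35Q53, 37K15.

**Keywords:** Asymptotics, Gelfand–Dickey hierarchy, Boussinesq equation, Riemann–Hilbert problem, Miura transformation.

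## 1. Introduction

The "good" Boussinesq equation
$$u_{tt}+\tfrac43(u^2)_{xx}+\tfrac13u_{xxxx}=0\tag{1.1}$$
belongs to the two-parameter family of Gelfand–Dickey equations
$$L_t=[(L^{m/n})_+,L],\qquad L=\partial_x^n+u_{n-2}\partial_x^{n-2}+\dots+u_0.\tag{1.2}$$
It corresponds to $(n,m)=(3,2)$ and $L=\partial_x^3+2u\partial_x+u_x+v$, where $u_t=v_x$. The case $(2,3)$ is the KdV equation, the case $(3,5)$ contains the Sawada–Kotera and Kaup–Kupershmidt equations, and the case $(4,3)$ contains the Hirota–Satsuma system.

Each equation (1.2) has a modified version [KW, DS]. Let $q_a$, $a\in\mathbb Z/n\mathbb Z$, be real functions with sum zero, and let $L_a=(\partial_x-q_{a+n-1})\cdots(\partial_x-q_a)$. The modified equation is
$$\partial_tq_a=\operatorname{res}L_{a+1}^{m/n}-\operatorname{res}L_a^{m/n},\tag{1.3}$$
where $\operatorname{res}$ denotes the coefficient of $\partial_x^{-1}$. The Miura transformation $q\mapsto L_0$ takes solutions of (1.3) to solutions of (1.2).

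Inverse scattering for operators of order $n$ was developed in the 1980s [BC, BDT], but the asymptotic theory has remained confined to low orders. For $2\times2$ Lax pairs, it goes back to Zakharov and Manakov [ZM], Its [I], and Deift and Zhou [DZ1]; see [HZ, WM] for higher flows. Deift [D] listed the Boussinesq equation with general data as an open problem. Charlier, Lenells, and Wang [CLW] found the asymptotics of global Schwartz class solutions of (1.1) in a sector, assuming that the data are solitonless and generic. The modified Boussinesq equation, the Miura transformation, the Painlevé region, and the Sawada–Kotera equation were treated in [CL2, CL3, WZ1, WZ2]. These works concern $n=3$, and their asymptotic results require weighted data and spectral assumptions. We know of no such result for general $n$, nor of one for unweighted data with $n\ge3$. Unweighted data for the defocusing Schrödinger equation have been studied by Chen [Ch]; see also [BD].

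In this paper we find the asymptotics of all Sobolev class solutions of (1.3), on the whole line, for all coprime $n,m\ge2$. Coprimality is exactly the condition that all components of the linearized equation disperse.

Section 2 contains the results and Section 3 outlines the proof. The direct problem is solved for compactly supported potentials in Section 4 and for unweighted potentials in Section 5. Section 6 treats a neighborhood of a critical point. The asymptotics of $q$, the phases, and the asymptotics of $u$ are derived in Sections 7, 8, and 9.

## 2. Main result

Fix coprime integers $n,m\ge2$. By a *potential* we mean a real function $q=(q_0,\dots,q_{n-1})\in H^\infty(\mathbb R)=\bigcap_sH^s(\mathbb R)$ with $\sum_aq_a=0$. Let $\omega=e^{2\pi i/n}$ and $\theta_j=\pi j/n$. For $1\le j\le n-1$, set
$$e_j=\frac{e^{i\theta_j}}{2\sin\theta_j},\qquad \kappa_j=2\operatorname{Im}e_j^m=\frac{2\sin m\theta_j}{(2\sin\theta_j)^m}\ne0,\qquad\sigma_j=\operatorname{sgn}\kappa_j.$$
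Let $\Sigma_j=\{e_j\xi:\xi>0\}$, oriented outward. The contour $\Sigma$ consists of these $n-1$ rays, their complex conjugates, and the origin.

### 2.1. Definition of the reflection coefficients

The equation $L_0\phi_0=\lambda\phi_0$ is equivalent to
$$\partial_x\phi_a=q_a\phi_a+\phi_{a+1},\qquad\phi_{a+n}=\lambda\phi_a.\tag{2.1}$$
With $\lambda=z^n$ and $\phi_a=z^ae^{xz}\mu_a$, this becomes
$$\partial_x\mu_a=q_a\mu_a+z(\mu_{a+1}-\mu_a),\qquad\mu_{a+n}=\mu_a.\tag{2.2}$$
For large $z$ in any direction not belonging to $\Sigma$, equation (2.2) has a unique bounded solution $\mu(x,z)$ that tends to $\mathbf 1=(1,\dots,1)$ as $x\to-\infty$. We will show that $\mu$ extends analytically to $\mathbb C\setminus\Sigma$ and that
$$\phi_+=\phi_-+r_j(\xi)\,\overline{\phi_-},\qquad z=e_j\xi\in\Sigma_j,\tag{2.3}$$
where $r_j$ is independent of $x$ and $|r_j|<1$ a.e. This defines the reflection coefficients $r_1,\dots,r_{n-1}$. We will also show that
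$$\sum_{j=1}^{n-1}\int_0^\infty\nu_j\,d\xi=\frac1{2n}\|q\|_{L^2}^2,\qquad\text{where }\nu_j=-\frac1{2\pi}\ln(1-|r_j|^2).\tag{2.4}$$

### 2.2. Statement of the main result

**Definition 2.1.** A *Sobolev class solution* of (1.3) is a solution $q\in C^\infty([0,\infty);H^\infty)$ such that $q(\cdot,t)$ is a potential for each $t$.

Let $r_j$ be the reflection coefficients of the initial data and write $\zeta=x/t$. If $\kappa_j\zeta<0$, define the following functions of $\zeta$:
$$\xi_j=\Big(\frac{-\zeta}{m\kappa_j}\Big)^{\frac1{m-1}},\quad\Psi_j=\zeta\xi_j+\kappa_j\xi_j^m,\quad b_j=m(m-1)|\kappa_j|\xi_j^{m-2},\quad\mathcal A_j=\sqrt{\frac{\nu_j(\xi_j)}{b_j}}.$$
If $\kappa_j\zeta\ge0$, set $\mathcal A_j=0$.

**Theorem 2.2 (Long-time asymptotics for (1.3)).** *Every potential is the initial value of a Sobolev class solution. For every Sobolev class solution there are real functions $\Phi_j(x,t)$, smooth in $x$ and with $\sup_x|\partial_x\Phi_j|=o(t^{-1/2})$, such that the waves*
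$$W_j(x,t)=t^{-1/2}\mathcal A_j(\zeta)\,e^{it\Psi_j(\zeta)+i\Phi_j(x,t)}\tag{2.5}$$
*satisfy, for each $a$ and each integer $k\ge0$,*
$$\lim_{t\to\infty}\Big\|\partial_x^kq_a-2\operatorname{Re}\sum_{j=1}^{n-1}\omega^{aj}(i\xi_j)^kW_j\Big\|_{L^2(\mathbb R,dx)}=0.\tag{2.6}$$
*In particular, $\|q(\cdot,t)\|_{L^\infty}\to0$.*

A little regularity of the $r_j$ determines the phases. Let $E_k(\zeta)=\{\xi>0:\zeta+m\kappa_k\xi^{m-1}>0\}$ and
$$\ln\delta(\zeta,z)=\sum_{k=1}^{n-1}\int_{E_k(\zeta)}\frac{z\,\nu_k(\xi)\,d\xi}{(z-e_k\xi)(z-\bar e_k\xi)}.\tag{2.7}$$

**Theorem 2.3 (Explicit phases).** *Suppose that each $r_j$ is locally Hölder continuous on $(0,\infty)$, with $|r_j|<1$ there. Then (2.6) holds with*
$$\Phi_j=\pi-\arg r_j(\xi_j)+\sigma_j\Big(\nu\ln(tb_j)-\frac\pi4-\arg\Gamma(i\nu)\Big)+2\chi_j(\zeta),\tag{2.8}$$
*where $\nu=\nu_j(\xi_j)$ and*
$$\chi_j(\zeta)=\lim_{\epsilon\downarrow0}\big[\sigma_j\nu\ln\epsilon+\operatorname{Im}\ln\delta(\zeta,e_j(\xi_j-i\epsilon))\big].$$

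An operator $L$ is *disconjugate* if it is a product of first-order operators with smooth real coefficients. Equivalently, no nonzero solution of $Lf=0$ has $n$ real zeros, counted with multiplicity [Co].

**Corollary 2.4 (Long-time asymptotics for (1.2)).** *Let $L(0)$ be disconjugate with real Schwartz class coefficients. Then $L(0)$ is the Miura image of a potential satisfying the hypothesis of Theorem 2.3. The resulting global $H^\infty$ solution of (1.2) obeys*
$$u_{n-2}(x,t)=\frac n{\sqrt t}\sum_{j=1}^{n-1}\frac{\xi_j\mathcal A_j}{\sin\theta_j}\cos\big(t\Psi_j+\Phi_j-\theta_j\big)+o(1)\quad\text{in }L^2(\mathbb R),\tag{2.9}$$
*with $\Phi_j$ given by (2.8).*

**Remark 2.5 (The Boussinesq equation).** Let $(n,m)=(3,2)$ and $k_0=|\zeta|/2$. Take $j=2$ for $x>0$ and $j=1$ for $x<0$. Then (2.9) reads
$$u=\frac{3^{5/4}k_0\sqrt\nu}{\sqrt{2t}}\cos\Big(\operatorname{sgn}(x)\sqrt3k_0^2t+\Phi_j-\frac{\pi j}3\Big)+o(1).$$
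For $x>0$, the amplitude and the terms of order $t$ and $\ln t$ in the phase agree with [CLW]. The constant term is written differently there because the eigenfunctions are normalized at $+\infty$. Proposition 9.1 shows that Corollary 2.4 applies to all data considered in [CLW].

**Remark 2.6 (Scope).** Our errors are measured in $L^2$ and come without a rate. They do not replace the pointwise estimates of [CLW, WZ1], and they do not resolve the Painlevé region, which carries no mass in the limit. Solutions of (1.2) outside the range of the Miura transformation are not treated.

### 2.3. Notation

- $C$ and $c$ denote positive constants that may change from line to line.
- $f_+$ and $f_-$ are the nontangential boundary values from the left and right, and $f^*(w)=\overline{f(\bar w)}$.
- We write $q_a=\sum_l\omega^{al}p_l$ and $\mu_a=\sum_l\omega^{al}v_l$, with $l\in\mathbb Z/n\mathbb Z$. Then $p_0=0$, $p_{-l}=\bar p_l$, $|q|^2=n\sum|p_l|^2$, and (2.2) becomes
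$$\partial_xv_l=z(\omega^l-1)v_l+\sum_kp_{l-k}v_k.\tag{2.10}$$

## 3. Overview of the proof

For functions $g=(g_1,\dots,g_{n-1})$ on $(0,\infty)$, let
$$\mathcal Cg(z)=\frac1{2\pi i}\sum_{j=1}^{n-1}\int_0^\infty\Big(\frac{e_j\,g_j(\xi)}{e_j\xi-z}-\frac{\bar e_j\,\overline{g_j(\xi)}}{\bar e_j\xi-z}\Big)d\xi.$$
This function has jump $g_j$ across $\Sigma_j$. Put $d_j=\ln\frac{1+|r_j|}{1-|r_j|}$, so that
$$2\pi\nu_j=2\ln\cosh(d_j/2),\qquad2\pi\nu_j\le d_j\le C(\sqrt{\nu_j}+\nu_j).\tag{3.1}$$

**Proposition 3.1.** *For every potential, the assertions of Section 2.1 hold. For each $x$ and $a$,*
$$\mu_a(x,\cdot)=\exp\mathcal Cg,\qquad\text{where }|g_j|\le d_j\text{ and }|\operatorname{Im}g_j|\le\pi/2.\tag{3.2}$$
*Along a Sobolev class solution, $r_j(\xi,t)=r_j(\xi)e^{-it\kappa_j\xi^m}$. Hence, on $\Sigma_j$,*
$$\mu_{a,+}=\mu_{a,-}+r_j(\xi)\,\omega^{-aj}e^{-i\Theta_j}\,\overline{\mu_{a,-}},\qquad\Theta_j=x\xi+t\kappa_j\xi^m.\tag{3.3}$$

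Scalar formulations of higher-order scattering problems, as Riemann problems with a shift, appear in [BZ]. The representation (3.2) is an analog of the similarity principle for generalized analytic functions [V]. Its proof combines the sign-counting function of Mallet-Paret and Smith [MS] with an approximation argument modeled on the $L^2$ nonlinear Fourier transform [TT].

The bounds in (3.2) do not depend on $x$ or $t$. They make $\mu$ compact at the scale $t^{-1/2}$ around almost every critical point, regardless of what happens at the origin or on the other rays. A Liouville argument identifies each limit with the parabolic cylinder model. This gives weak limits of $q$ on intervals of length of order $\sqrt t$. By (2.4), these limits account for the entire $L^2$ norm, so the convergence is strong.

## 4. Compactly supported potentials

Let $\lambda\in\mathbb R\setminus\{0\}$ and let $f=(f_a)$ be a nonzero real solution of (2.1). At points where no $f_a$ vanishes, let $Z(x)$ be the number of sign changes in $f_0(x),\dots,f_n(x)$.

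**Lemma 4.1.** *For any potential, $Z$ is defined off a discrete set and is nonincreasing. It drops strictly at every point where two consecutive entries of $f$ vanish.*

*Proof.* Suppose that $f_a(x_0)f_b(x_0)\ne0$ and that the $k=b-a-1\ge1$ entries in between vanish at $x_0$. By (2.1), $f_{b-i}(x)\sim f_b(x_0)(x-x_0)^i/i!$ for $0\le i\le k$. Thus $f_a,\dots,f_b$ has at most one sign change just to the right of $x_0$, and at least $k$ just to the left. The two numbers have the same parity. ∎

A *mode* is a free solution $(z^ae^{xz})_a$ with $z^n=\lambda$. It has *index* $l$ if $|\arg z|=\theta_l$, where $0\le l\le n$. Let $F_l$ be the space of real combinations of the modes of index $l$. Nonzero elements of $F_l$ have $Z=l$, and their growth rate decreases with $l$.

For the rest of this section, $q$ has compact support. A solution is then a combination of modes on either side of the support. Let $l_-$ be the largest index present on the left and $l_+$ the smallest index present on the right. These modes dominate at $-\infty$ and $+\infty$, respectively, so
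$$l_+\le Z(x)\le l_-.\tag{4.1}$$

Let $z\in\Sigma_j$ and $\lambda=z^n$. Let $\mathcal F_j$ be the space of real solutions having only indices $\le j$ on the left and only indices $\ge j$ on the right. We identify $F_j$ with $\mathbb C$ through $\gamma\mapsto(\operatorname{Re}\gamma z^ae^{xz})_a$.

**Lemma 4.2.** *The maps taking $f\in\mathcal F_j$ to its left or right $F_j$-component, or to $(f_a(x),f_{a+1}(x))\in\mathbb R^2$, are bijective. The resulting map from the left to the right component has the form*
$$T\gamma=\alpha\gamma+\bar\beta\bar\gamma,\qquad|\beta|<|\alpha|.$$

*Proof.* The space $\mathcal F_j$ is the intersection of spaces of dimensions $j+1$ and $n-j+1$, so $\dim\mathcal F_j\ge2$. By (4.1), each nonzero element has $l_-=l_+=j$ and $Z\equiv j$. Together with Lemma 4.1, this makes all the maps injective, hence bijective. The orientation of $\mathcal F_j$ given by $(f_0(x),f_1(x))$ is independent of $x$. Letting $x\to\pm\infty$ gives $\det T=|\alpha|^2-|\beta|^2>0$. ∎

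Let $D_j=\{\theta_j<\arg z<\theta_{j+1}\}$ for $0\le j\le n-1$. For $z\in D_j$, order the $n$th roots $z_1,\dots,z_n$ of $z^n$ by decreasing real part; then $z=z_{j+1}$. Let $s(z)$ be the matrix taking the left coefficients of a solution, in this basis of modes, to its right coefficients. It extends from $D_j$ to an entire function. Denote its leading principal minors by $\Delta_k$, with $\Delta_0=\Delta_n=1$.

If $\Delta_j\ne0$, Cramer's rule gives a unique solution $\phi$ that equals the mode $z$ plus a combination of the modes $z_1,\dots,z_j$ on the left, and contains none of $z_1,\dots,z_j$ on the right. This is the solution of Section 2.1, and
$$\mu(+\infty,z)=\tau(z)\mathbf 1,\qquad\tau=\Delta_{j+1}/\Delta_j.$$
The potential matrix in (2.10) has zero diagonal. Hence, by [BC], $\Delta_k=1+O(z^{-1})$ and $\mu=\mathbf 1+O(z^{-1})$ as $z\to\infty$ in $\bar D_j$. These estimates are uniform along the path of potentials $\epsilon q$, $0\le\epsilon\le1$.

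**Lemma 4.3.** *The functions $\Delta_k$ and $\mu_a(x,\cdot)$ have no zeros in $\bar D_j$. On $\Sigma_j$, equation (2.3) holds with*
$$r_j=-\beta/\bar\alpha,\qquad\tau_-=\alpha,\qquad\tau_+=\tau_-(1-|r_j|^2).\tag{4.2}$$

*Proof.* The matrix $s(0)$ represents $\operatorname{diag}(\exp\int q_a)$ in the discrete Fourier basis. It is therefore positive definite, and $\Delta_k(0)>0$.

Suppose $\Delta_k$ vanishes at another boundary point of $D_j$. There $\lambda$ is real, and some nonzero solution contains only $z_1,\dots,z_k$ on the left and only $z_{k+1},\dots,z_n$ on the right. If $z_k$ and $z_{k+1}$ have different indices, its real or imaginary part contradicts (4.1). Otherwise $z_{k+1}=\bar z_k$, and the complexification of $T$ sends one of these two modes to a multiple of the other. This means $\alpha=0$, contradicting Lemma 4.2. So $\Delta_k$ has no boundary zeros for any of the potentials $\epsilon q$. By the argument principle, it has no interior zeros either.

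On $\Sigma_j$, both $\phi_+$ and $\phi_-$ belong to $\mathcal F_j\otimes\mathbb C$. The left component of index $j$ of $\phi_-$ is the mode $z$. That of $\phi_+$ is the mode $z$ plus some multiple $r_j$ of the mode $\bar z$. Lemma 4.2 gives (2.3). Comparing right components gives $\tau_-=\alpha$, $\beta+r_j\bar\alpha=0$, and $\tau_+=\alpha+r_j\bar\beta$, which is (4.2). Since $\tau_\pm(0)\ne0$, we also have $|r_j(0)|<1$.

The real and imaginary parts of $\phi_-$ form a basis of $\mathcal F_j$. Thus $\mu_{a,-}\ne0$ on $\Sigma_j$ by Lemma 4.2, and $\mu_{a,+}\ne0$ by (2.3). For $z\ge0$, equation (2.2) preserves positivity as $x$ increases, so $\mu_a>0$. For $z<0$, it preserves positivity as $x$ decreases, so $\tau$ is real and $\mu_a/\tau>0$. The jump relation and $|r_j(0)|<1$ show that $\mu_a(x,0)\ne0$ in every sector. The same homotopy now excludes interior zeros. ∎

Extend $\mu$ to the lower half-plane by $\mu=\mu^*$. In each sector, choose the branch of $\ln\mu_a$ that vanishes at infinity. By continuity, its jump across $\Sigma_j$ is the principal logarithm of a number at distance $|r_j|$ from $1$. Cauchy's formula, applied sector by sector, gives (3.2). In the same way,
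$$\ln\tau(z)=\mathcal C[-2\pi\nu](z)=\sum_j\int_0^\infty\frac{z\,\nu_j(\xi)\,d\xi}{(z-e_j\xi)(z-\bar e_j\xi)}.\tag{4.3}$$

## 5. Unweighted potentials

### 5.1. Two auxiliary lemmas

**Lemma 5.1.** *In a closed sector meeting $\Sigma$ only at $0$, the normalized solution $\mu$ exists and is unique for $|z|>C\|q\|_{L^2}^2$. It has a limit $\tau(z)\mathbf 1$ at $+\infty$ and depends continuously on $q\in L^2$, uniformly in $x$. Moreover, $z\ln\tau(z)\to\|q\|_{L^2}^2/(2n)$ as $z\to+\infty$.*

*Proof.* Bounded normalized solutions of (2.10) are the solutions of
$$v_0=1+\int_{-\infty}^x\sum_{k\ne0}p_{-k}v_k,\qquad v_l=G_l*\sum_kp_{l-k}v_k\quad(l\ne0),\tag{5.1}$$
where $G_l$ is the kernel of $(\partial_x+z(1-\omega^l))^{-1}$ and $|G_l(x)|\le e^{-c|zx|}$. In the norm $\sum_l\|v_l\|_{L^\infty}+|z|^{1/2}\sum_{l\ne0}\|v_l\|_{L^2}$, the integral operator has norm at most $C|z|^{-1/2}\|q\|_{L^2}$. The Neumann series proves the first assertions. With the unitary Fourier transform, it also gives
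$$\tau(z)=1+\sum_{l\ne0}\int\frac{|\hat p_l(\xi)|^2\,d\xi}{i\xi+z(1-\omega^l)}+O(|z|^{-3/2}).\tag{5.2}$$
The limit follows because $\|p_l\|_{L^2}=\|p_{-l}\|_{L^2}$ and $\operatorname{Re}(1-\omega^l)^{-1}=\frac12$. ∎

Together with (4.3), this proves (2.4) for compactly supported potentials.

**Lemma 5.2.** *Let $D$ be a disk centered on $\mathbb R$, let $I=D\cap\mathbb R$, and let $\mathcal Kg(w)=\frac1{2\pi i}\int_I\frac{g(s)\,ds}{s-w}$. Suppose that $f_k=\exp(h_k+\mathcal Kg_k)$ satisfies $f_{k,+}=f_{k,-}+\rho_k\overline{f_{k,-}}$ a.e. on $I$, where*

*(a) the $h_k$ are analytic in $D$ and converge locally uniformly to $h$;*

*(b) $g_k\to g$ weakly in $L^1(I)$, $|\operatorname{Im}g_k|\le\pi/2$, and $|g_k|\le d^{(k)}$ with $d^{(k)}$ convergent in $L^1(I)$;*

*(c) $|\rho_k|\le1$ and $\rho_k\to\rho$ in measure.*

*Then $f=\exp(h+\mathcal Kg)$ satisfies $f_+=f_-+\rho\overline{f_-}$ a.e. If $g$ is bounded, then $f$ is locally of Hardy class $H^{3/2}$ on both sides of $I$.*

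*Proof.* In each half-plane, the argument of $\exp2\mathcal K(i\operatorname{Im}g_k)$ is, up to sign, the Poisson integral of $\operatorname{Im}g_k$. So this function has nonnegative real part. By Smirnov's theorem, its square root divided by $(w\pm i)^2$ is bounded in $H^{3/2}(\mathbb C_\pm)$. The same applies to $g$, which proves the last assertion.

Let $O_k^\pm=\exp(\mp\mathcal Kd^{(k)})$ in $\mathbb C_\pm$. Then $|O_k^\pm|\le1$ and $|O_k^\pm\exp\mathcal K\operatorname{Re}g_k|\le1$. Hence the boundary values of $O_k^\pm f_k$ converge weakly in $L^{3/2}_{\rm loc}(I)$ to those of $O^\pm f$. By Kolmogorov's weak-type inequality, the boundary values of $O_k^\pm$ converge in measure. On $I$ we have $O_k^-=\overline{O_k^+}$, so the jump relation reads
$$O_k^-\,(O_k^+f_{k,+})=O_k^+\,(O_k^-f_{k,-})+\rho_kO_k^-\,\overline{(O_k^-f_{k,-})}.$$
Pass to the limit and divide by $|O^+|^2$, which is positive a.e. ∎

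### 5.2. Convergence of the reflection coefficients

Fix a potential $q$. Let $\mathcal Q$ be the set of potentials $\eta q$ with $\eta\in C_c^\infty$ and $0\le\eta\le1$. Choose $q^N\in\mathcal Q$ equal to $q$ on $[-N,N]$ and supported in $[-N-1,N+1]$.

**Lemma 5.3.** *As $N\to\infty$, $r_j^N$ converges locally in measure and $d_j^N$ converges in $L^1(d\xi/(1+\xi))$.*

*Proof.* In Steps 1–3, $z=e_j\xi$ with $\xi$ in a compact set $K\subset(0,\infty)$.

*Step 1: the space $\mathcal F_j$ is close to $F_j$ for large $|x|$.* Let $\Pi$ be the spectral projection of the free system (2.1) for the eigenvalues $z,\bar z$. We claim that
$$|f(x)-\Pi f(x)|=o(1)\,|f(x)|\quad\text{as }|x|\to\infty,\tag{5.3}$$
uniformly in the potential in $\mathcal Q$, in $\xi\in K$, and in $f\in\mathcal F_j$. Given any sequence of such data with $|x_k|\to\infty$, a subsequence of $f(x_k+\cdot)/|f(x_k)|$ converges to a nonzero free solution. This solution has $Z\equiv j$, so it belongs to $F_j$. The claim follows.

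Write $\Pi f(x)=(\operatorname{Re}\gamma(x)z^ae^{xz})_a$. For large $|x|$ and $|x'|$, (5.3) shows that $T(x',x):\gamma(x)\mapsto\gamma(x')$ is a well-defined isomorphism. It is the identity if the potential vanishes between $x$ and $x'$, and $T(\infty,-\infty)=T$.

*Step 2: locality.* Write $T_1\simeq T_2$ if $T_1=(I+o(1))T_2(I+o(1))$. We claim that two potentials in $\mathcal Q$ that agree on $[x,x']$ have $T_1(x',x)\simeq T_2(x',x)$ as $|x|,|x'|\to\infty$.

The adjoint of (2.1) takes the form (2.1) after the substitution $(x,a)\mapsto(-x,-a)$. So the first potential has a two-dimensional space of adjoint solutions $f^\dagger$ satisfying the analog of (5.3), with leading part $(\operatorname{Re}\gamma^\dagger z^{-a}e^{-xz})_a$. If $f$ lies in the space $\mathcal F_j$ of either potential, then $\sum_af_a^\dagger f_a$ is constant on $[x,x']$. At both endpoints, this bilinear form equals
$$\tfrac n2\operatorname{Re}(\gamma^\dagger\gamma)+o(|\gamma^\dagger||\gamma|).$$
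Thus both $T_i(x',x)$ are related by $\simeq$ to the inverse transpose of the map $\gamma^\dagger(x)\mapsto\gamma^\dagger(x')$. This proves the claim.

*Step 3: convergence on $K$.* Let $N'>N$. Let $q^\pm\in\mathcal Q$ agree with $q^{N'}$ for $\pm x\ge N$ and vanish for $\pm x\le N-1$. The unit intervals near $\pm N$ contribute factors $I+o(1)$. Splitting the line at $\pm N$ and using Step 2, we find
$$T[q^{N'}]=T_+\,T[q^N]\,T_-,\qquad T_\pm\simeq T[q^\pm].$$
By (2.4), the functions $\nu_k[q^\pm]$ tend to zero in $L^1$ as $N\to\infty$. Then (4.2), (4.3), and Kolmogorov's inequality show that $T_\pm\to I$ in measure on $K$.

The number $-\bar r_j$ is the Beltrami coefficient of $T$, and $d_j=\ln(\|T\|\|T^{-1}\|)$. Multiplying $T$ on the left by a map close to $I$ moves $r_j$ a small hyperbolic distance. Multiplying on the right by such a map applies a disk automorphism close to the identity. Hence $r_j^N$ is Cauchy in measure on $K$. Moreover,
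$$|d_j^{N'}-d_j^N|\le d_j[q^+]+d_j[q^-]+o(1),$$
so $d_j^N$ is Cauchy in $L^1(K)$ by (3.1).

*Step 4: the endpoints.* By (2.4) and (3.1), $\int_R^\infty d_j^N\,d\xi/\xi\le CR^{-1/2}$ for $R\ge1$. For $z>0$, (4.3) gives $\int_0^z\nu_j^Nd\xi\le Cz\ln\tau^N(z)$. It remains to show that $z\ln\tau^N(z)\to0$ as $z\downarrow0$, uniformly in $N$.

Let $h_a=z\mu^N_{a+1}/\mu^N_a>0$, $S=\sum_a(h_a-z)$, and $V=(\sum_a(h_{a+1}-h_a)^2)^{1/2}$. Since $\prod_ah_a=z^n$, we have $|h_a-z|\le CV$ and $S=\sum_a(h_a-z-z\ln(h_a/z))\ge0$. It follows that $S\le CV$ and $zS\le CV^2$. Equation (2.2) gives $n\ln\tau^N=\int S\,dx$ and
$$S'=-\sum_aq^N_{a+1}(h_{a+1}-h_a)-\tfrac12V^2\le|q|^2-c(S^2+zS).$$
As $S(-\infty)=0$, we get $\|S\|_{L^2}\le C$. Given $X>0$, choose $X'\in[X,2X]$ with $S(X')\le CX^{-1/2}$. Integrate the inequality over $(-\infty,-X)$ and $(X',\infty)$, and use Cauchy–Schwarz on $[-X,X']$. This gives
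$$z\int S\,dx\le C\Big(\int_{|x|>X}|q|^2dx+X^{-1/2}+zX^{1/2}\Big).$$
Let $z\to0$ and then $X\to\infty$. ∎

### 5.3. Proof of Proposition 3.1

Let $r_j=\lim r_j^N$. Since $d_j=\lim d_j^N$ is finite a.e., we have $|r_j|<1$ a.e. By (3.2) for $q^N$, the functions $\mu^N$ are locally bounded in $\mathbb C\setminus\Sigma$, uniformly in $x$ and $N$. By Lemma 5.1 and Vitali's theorem, they converge to an analytic continuation of $\mu$ that solves (2.2).

By Lemma 5.3, the densities $g^N$ are weakly precompact in $L^1(d\xi/(1+\xi))$. This gives (3.2), and Lemma 5.2 gives (2.3). Formula (4.3) also passes to the limit, and $\nu_j\in L^1$ by Fatou's lemma. Multiplying (4.3) by $z$ and letting $z\to+\infty$ yields (2.4).

Equation (1.3) is the compatibility condition of (2.1) and $\partial_t\phi_a=(L_a^{m/n})_+\phi_a$ [KW, DS]. By (2.1), the latter equation has the form
$$\partial_t\phi_a=\phi_{a+m}+\sum_{0\le l<m}B_{al}\,\phi_{a+l},$$
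where the $B_{al}$ are real differential polynomials in $q$ without constant term. Evolve the normalized eigenfunction by this equation. The $B_{al}$ are bounded and vanish as $|x|\to\infty$, locally uniformly in $t$. Hence, for large $z$, the functions $z^{-a}e^{-xz-tz^m}\phi_a$ stay bounded and normalized. By uniqueness and analyticity, they equal $\mu_a(x,t,z)$ for all $z\notin\Sigma$. On $\Sigma_j$ both linear equations have real coefficients, so the evolved $\phi$ satisfies (2.3) with the initial $r_j$. This is (3.3). ∎

## 6. Local analysis at a critical point

From now on, $q$ is a Sobolev class solution. Fix $j$ and $\zeta$ with $\kappa_j\zeta<0$. Assume that $\xi_0=\xi_j(\zeta)$ is a Lebesgue point of $r_j$ and $d_j$, and that $r_0=r_j(\xi_0)$ satisfies $0<|r_0|<1$. Write $\sigma=\sigma_j$, $\nu=\nu_j(\xi_0)$, and $\ell=\sqrt{tb_j}$. Introduce variables $y,w$ by
$$x=\zeta t+\ell y,\qquad z=e_j(\xi_0+w/\ell).$$
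With $\Theta_0=x\xi_0+t\kappa_j\xi_0^m$, we have, locally uniformly in $y$ and $w$,
$$\Theta_j=\Theta_0+yw+\tfrac\sigma2w^2+o(1),\qquad t\Psi_j(x/t)=\Theta_0-\tfrac\sigma2y^2+o(1).\tag{6.1}$$

**Proposition 6.1.** *Suppose that $\int_{-R}^R\ell^2|q|^2dy$ is bounded along a sequence $t\to\infty$. Then, along a subsequence and for some real constant $\Phi$,*
$$P_t:=\ell e^{-i\Theta_0}p_j\rightharpoonup\sqrt\nu\,e^{i\Phi}e^{-i\sigma y^2/2}\quad\text{in }L^2((-R,R),dy).$$

*Proof.* We pass to subsequences freely, and assume $P_t\rightharpoonup P$.

*Step 1: bounds in $w$.* In (3.2), the integrals over the complement of $\{|\xi-\xi_0|<\xi_0/2\}\subset\Sigma_j$ are analytic and uniformly bounded near $e_j\xi_0$. Therefore
$$\mu_a=C_a(x,t)\exp\Big(\frac1{2\pi i}\int_{\mathbb R}\tilde g(s)\Big(\frac1{s-w}-\frac s{1+s^2}\Big)ds+O(|w|/\ell)\Big),\tag{6.2}$$
where the error term is analytic across $\mathbb R$, $|\operatorname{Im}\tilde g|\le\pi/2$, and
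$$|\tilde g(s)|\le d_j(\xi_0+s/\ell)\,1_{\{|s|<\ell\xi_0/2\}}.$$
Since $\xi_0$ is a Lebesgue point, this majorant tends to the constant $d_j(\xi_0)$ in $L^1(ds/(1+s^2))$, and its integral against $(1+|s|)^{-1}$ is $O(\ln t)$. So for $w,w'$ in a compact subset of $\mathbb C\setminus\mathbb R$ and all $x\in\mathbb R$,
$$t^{-C}\le|\mu_a(w)|\le t^C,\qquad|\mu_a(w)|\le C|\mu_a(w')|.\tag{6.3}$$
Let $N_t$ be the value of $|\mu|$ at $y=0$, $w=-i$.

*Step 2: the limiting differential equation.* Let $M(R')=\sup_{|y|\le R'}|\mu|$. On the $x$-interval $|y|\le R$, we have $\|q\|_{L^2}\le C\ell^{-1/2}$ and $\|q\|_{L^1}\le C$.

For $l\ne0,-j$, the real part of $z(\omega^l-1)$ stays away from zero. Since $v_l$ is bounded in $x$, it is given by the convolution in (5.1). Hence, if $R'+\epsilon\le R$,
$$\sup_{|y|\le R'}|v_l|\le C\ell^{-1/2}M(R'+\epsilon)+t^Ce^{-c\epsilon\ell},\qquad l\ne0,-j.\tag{6.4}$$
For $l=0$ and $l=-j$, the coefficient $z(\omega^l-1)$ equals $0$ and $-i(\xi_0+w/\ell)$, respectively. Gronwall's inequality for these two components gives
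$$M(R')\le CN_t+C\ell^{-1/2}M(R'+\epsilon)+t^Ce^{-c\epsilon\ell}.$$
By (6.3), $M(R)\le t^CN_t$ and $N_t\ge t^{-C}$. A fixed number of iterations, with $\epsilon$ small, therefore yields $M(R')\le C_{R'}N_t$ for each $R'<R$. By (6.4), $v_l/N_t\to0$ for $l\ne0,-j$.

Equation (2.10) now shows that $v_0/N_t$ and $e^{i\Theta_0}v_{-j}/N_t$ have $y$-derivatives bounded in $L^2_{\rm loc}$. By the theorems of Arzelà–Ascoli and Montel, they converge locally uniformly on $(-R,R)\times(\mathbb C\setminus\mathbb R)$. Their limits $A$ and $B$ are not both zero, and
$$\partial_yA=PB,\qquad\partial_yB=-iwB+\bar PA.\tag{6.5}$$

*Step 3: the limiting jump.* Fix $y$ and take a further subsequence along which $e^{-i\Theta_0}\to\varepsilon$. Then $\mu_a/N_t\to A+\omega^{-aj}\varepsilon B$. This limit is either zero or of the form (6.2), with no error term and with bounded $\tilde g$. As in the proof of Lemma 5.2, its square is, in each half-plane, a bounded function times a function with nonnegative real part. Since $\omega^{-aj}$ takes at least two values, $A$ and $B$ are locally of class $H^{3/2}$, and
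$$|A|^2+|B|^2\le C\,\frac{1+|w|^2}{|\operatorname{Im}w|}.\tag{6.6}$$
Lemma 5.2, (3.3), and (6.1) give
$$A_+=A_-+\rho\overline{B_-},\qquad B_+=B_-+\rho\overline{A_-},\qquad\rho=r_0e^{-i(yw+\sigma w^2/2)}.$$
Equivalently,
$$(A,B^*)_+=(A,B^*)_-\begin{pmatrix}1-|\rho|^2&-\bar\rho\\\rho&1\end{pmatrix}.$$

*Step 4: identification.* The matrix $\mathsf m_y$ of Lemma A.1 has the same jump, and it is bounded with determinant one. Hence $(A,B^*)\mathsf m_y^{-1}$ is entire. By (6.6) and the mean value inequality on disks of radius $|w|$, it is $O(|w|^{1/2})$. It is therefore a vector $(c_1,c_2)$ independent of $w$. Evaluation at $w=i$ shows that this vector is continuous in $y$.

Let $w\to\infty$ along the imaginary axis. By (A.1) and $\delta_0^*=\delta_0^{-1}$,
$$A=(c_1+O(w^{-1}))\delta_0,\qquad B=(\bar c_2+O(w^{-1}))\delta_0,\tag{6.7}$$
locally uniformly in $y$. Divide the second equation in (6.5) by $w\delta_0$ and take the limit as distributions in $y$. We find $c_2=0$. Then (A.1) gives
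$$B=\big(i\bar c_1\bar\beta_0e^{i\sigma y^2/2}w^{-1}+O(w^{-2})\big)\delta_0.$$
Now divide both equations in (6.5) by $\delta_0$ and take the limit. The first shows that $c_1$ is constant, and $c_1\ne0$ because $(A,B)\not\equiv0$. The second gives
$$P=-\beta_0\,e^{2i\arg c_1}e^{-i\sigma y^2/2}.\tag{6.8}$$
Since $|\beta_0|=\sqrt\nu$, the proposition follows. ∎

## 7. Asymptotics of $q(x,t)$

We prove Theorem 2.2. Existence and uniform Sobolev bounds are provided by Lemma B.1.

### 7.1. Convergence in $L^2$

For $\Phi\in\mathbb R^{n-1}$, let $\mathcal W^\Phi_a=2\operatorname{Re}\sum_j\omega^{aj}W_j$, with constant phases $\Phi_j$ in (2.5). Fix $R>0$, let $J=[\zeta t-R\sqrt t,\zeta t+R\sqrt t]$, and set
$$M_t(\zeta)=\frac t{|J|}\int_J|q|^2dx,\qquad\mathcal E_t(\zeta)=\min_\Phi\frac t{|J|}\int_J|q-\mathcal W^\Phi|^2dx,\qquad M_\infty=2n\sum_j\mathcal A_j^2.$$
Since $|d\zeta/d\xi_j|=b_j$, Fubini's theorem and (2.4) give
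$$\int M_t\,d\zeta=\|q\|_{L^2}^2=\int M_\infty\,d\zeta.\tag{7.1}$$

For almost every $\zeta$, each $\xi_j(\zeta)$ is a Lebesgue point of $r_j$ and $d_j$, and $\zeta$ is an $L^2$-Lebesgue point of each $\mathcal A_j$. Fix such a $\zeta$ and a sequence along which $M_t(\zeta)$ is bounded. We have
$$q\cdot\mathcal W^\Phi=2n\sum_j\operatorname{Re}(p_j\overline{W_j}),\qquad|\mathcal W^\Phi|^2=2n\sum_j\big(|W_j|^2+\operatorname{Re}W_jW_{n-j}\big).$$
A nonzero product $W_jW_{n-j}$ oscillates with frequency $\xi_j+\xi_{n-j}>0$ and averages out on $J$. For each $j$ with $\mathcal A_j(\zeta)\ne0$, choose $\Phi_j$ as in Proposition 6.1. By (6.1), the averages over $J$ of $t\,q\cdot\mathcal W^\Phi$ and $t|\mathcal W^\Phi|^2$ both tend to $M_\infty(\zeta)$ along a subsequence. Along it,
$$0\le\mathcal E_t(\zeta)\le M_t(\zeta)-M_\infty(\zeta)+o(1).\tag{7.2}$$

It follows that $\liminf M_t\ge M_\infty$ a.e. By (7.1) and Scheffé's lemma, $M_t\to M_\infty$ in $L^1$. Every sequence of times thus has a subsequence along which $M_t\to M_\infty$ a.e., and then $\mathcal E_t\to0$ a.e. by (7.2). Moreover, $\mathcal E_t$ is bounded by $2M_t$ plus a constant times a local average of $M_\infty$, and this majorant converges in $L^1$. We conclude that
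$$\int\mathcal E_t\,d\zeta\to0.\tag{7.3}$$

By a diagonal argument, (7.3) remains true for some $R=R(t)\to\infty$ with $R=o(\sqrt t)$. The integral in (7.3) is the average, over all partitions of $\mathbb R$ into intervals $J$ of length $2R\sqrt t$, of
$$\sum_J\min_\Phi\int_J|q-\mathcal W^\Phi|^2dx.$$
Choosing a partition for which this sum is at most the average, we obtain (2.6) for $k=0$ with piecewise constant phases in $[0,2\pi]$.

Mollify these phases at the scale $\sqrt{Rt}$. Then $|\partial_x\Phi_j|\le C(Rt)^{-1/2}$. The phases change only on a fraction $O(R^{-1/2})$ of each interval, and the intervals have length $o(1)$ in the variable $\zeta$. As $\mathcal A_j^2\in L^1$, the resulting error is $o(1)$.

### 7.2. Derivatives

For fixed $h$, we have $W_j(\cdot+h,t)-e^{ih\xi_j}W_j(\cdot,t)\to0$ in $L^2$. This follows from $\Psi_j'=\xi_j$, the slow variation of $\Phi_j$, and the continuity of translations of $\mathcal A_j$ in $L^2$. Integrating against a Schwartz kernel, we get
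$$\vartheta(-i\partial_x)W_j-\vartheta(\xi_j)W_j\to0\quad\text{in }L^2,\qquad\vartheta\in C_c^\infty(\mathbb R).$$
Now $p_j=W_j+\overline{W_{n-j}}+o(1)$. Taking $\vartheta$ supported in $(0,\infty)$ and using the uniform $H^k$ bound on $q$, we see that $\xi_j^k\mathcal A_j\in L^2$. Taking $\vartheta(\xi)$ to be $(i\xi)^k$ cut off at a large frequency, and using the $H^{k+1}$ bound for the remainder, we obtain (2.6) for all $k$.

Finally, the $L^2$ norm of $W_j$ on unit intervals tends to zero uniformly. The same is then true of $q$, and the $H^1$ bound gives $\|q\|_{L^\infty}\to0$. ∎

## 8. The phases

Assume the hypothesis of Theorem 2.3. Fix $\zeta\ne0$, let $x=\zeta t$, and write $\mu_0=\exp\mathcal Cg$. Set $g_k^\infty=-2\pi\nu_k1_{E_k(\zeta)}$, so that $\delta=\exp\mathcal Cg^\infty$.

**Lemma 8.1.** *For each compact $K\subset(0,\infty)$ there is $\gamma>0$ with the following property. If $h$ is small and $I\subset K$ is an interval of length at most $h$, at distance at least $h$ from any critical point of $\Theta_k$, then*
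$$\Big|\int_I(g_k-g_k^\infty)\,d\xi\Big|\le Ch\big(h^\gamma+(th^2)^{-\gamma}\big).$$

*Proof.* Drop the index $k$, regard $\mu_0$ as a function of $\xi=z/e_k$, and let $U=e^{-i\Theta}\mu_0^*/\mu_0$. Up to sign and a bounded term, $\ln|\mu_0^*/\mu_0|$ is the Poisson integral of the restriction of $\operatorname{Re}g$ to a neighborhood of $K$. So it is bounded near $K$.

On $I$ we have $|\partial_\xi\Theta|\ge cth$. Move the contour a distance $ch$ into the half-plane where $e^{-i\Theta}$ decays, keeping the endpoints fixed. This gives
$$\Big|\int_IU_\mp^p\,d\xi\Big|\le\frac{C^p}{th},\qquad p\ge1,\quad\text{if }\pm\partial_\xi\Theta>0\text{ on }I.\tag{8.1}$$
The jump relation (3.3) and its conjugate imply
$$e^g=1-|r|^2+rU_-,\qquad(1-|r|^2)e^{-g}=1-|r|^2-(1-|r|^2)rU_+.$$
Both numbers are at distance $|r|$ from $1$, and $|r|\le\varrho<1$ on $K$. Use the first identity if $\partial_\xi\Theta>0$ and the second if $\partial_\xi\Theta<0$. Expand the logarithm of the right-hand side, and also $\ln(1-|r|^2)$, in Taylor series about $1$ up to order $N$. In either case, $g-g^\infty$ equals a polynomial in $U_\mp$ without constant term, up to an error $O(\varrho^N)$.

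Freezing $r$ on $I$ costs $O(C^Nh^{\gamma_0})$, where $\gamma_0$ is a Hölder exponent of $r$. By (8.1), the integral in the lemma is at most
$$Ch\big(\varrho^N+C^N(h^{\gamma_0}+(th^2)^{-1})\big).$$
Optimizing over $N$ proves the lemma. ∎

*Proof of Theorem 2.3.* The lemma and the bound $|g_k-g_k^\infty|\le2d_k$ show that $g\rightharpoonup g^\infty$ in $L^1(d\xi/(1+\xi))$.

In the setting of Section 6, evaluate $\ln(\mu_0/\delta)=\mathcal C(g-g^\infty)$ at $y=0$ and $w=-iX^2$, with $X$ large. The interval $|\xi-\xi_0|\le X/\ell$ on $\Sigma_j$ contributes $O(X^{-1})$. By Lemma 8.1 and integration by parts on dyadic intervals, the set $X/\ell\le|\xi-\xi_0|\le h$ contributes $O(h^\gamma+X^{-2\gamma})$. For fixed $h$, the remaining integrals tend to zero. Letting $t\to\infty$ and then $h\to0$, we get
$$\limsup_{t\to\infty}|\ln(\mu_0/\delta)|\le C(X^{-1}+X^{-2\gamma}).\tag{8.2}$$

Near $z=e_j\xi_0$, the singular part of (2.7) is $i\int\nu_j(\xi)(\xi-z/e_j)^{-1}d\xi$, taken over $\sigma(\xi-\xi_0)>0$. Since $\nu_j$ is Hölder continuous, $\chi_j$ exists and is continuous in $\zeta$. For $w$ on the negative imaginary axis,
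$$\arg(\delta/\delta_0(w))=\sigma\nu\ln\ell+\chi_j+o(1).$$
On the other hand, by (6.7) with $c_2=0$, the limit of $\mu_0/N_t$ is $(c_1+O(w^{-1}))\delta_0$. Letting $X\to\infty$ in (8.2), we conclude that
$$\sigma\nu\ln\ell+\chi_j\to\arg c_1\pmod{2\pi}.$$
By (6.8) and (A.2), the constant $\Phi$ in Proposition 6.1 is the limit, modulo $2\pi$, of the expression (2.8).

Where $\mathcal A_j\ne0$, the expression (2.8) varies by $o(1)$ modulo $2\pi$ on $x$-intervals of length $O(\sqrt t)$. The proof of (7.3) therefore applies with $R=1$ and with these phases in place of the minimum over $\Phi$. This gives (2.6) for $k=0$, and the argument of Section 7.2 gives it for all $k$. ∎

## 9. Asymptotics of $u(x,t)$

We use the following facts about operators $L$ with Schwartz class coefficients [BDT]. For $\lambda\ne0$, there are bases of solutions asymptotic to the modes on each half-line. The functions $\Delta_k$ and $\Delta_j\phi_0$ of Section 4 are still defined. They are analytic in $D_j$ and smooth in $\bar D_j\setminus\{0\}$, and $\Delta_k\to1$ and $z^{-i}e^{-xz}\partial_x^i\phi_0\to1$ as $z\to\infty$ for $0\le i<n$.

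*Proof of Corollary 2.4.* Write $L(0)=(\partial_x-q_{n-1})\cdots(\partial_x-q_0)$. The sum $q_0+\dots+q_{k-1}$ is the logarithmic derivative of the Wronskian of a basis of $\ker(\partial_x-q_{k-1})\cdots(\partial_x-q_0)\subset\ker L(0)$. At either end of the line, each nonzero element of $\ker L(0)$ is a nonzero polynomial plus a rapidly decreasing function. The same is then true of this Wronskian. Hence $\partial_x^kq=O(|x|^{-1-k})$, and $q$ is a potential.

Since $q$ and its derivatives vanish at infinity, solutions of (2.1) have the same leading behavior as in the compactly supported case. So (4.1), Lemma 4.2, and the parts of Lemma 4.3 concerning the open rays apply unchanged. They show that $\Delta_k\ne0$, $\phi_{0,-}\ne0$, and $|r_j|<1$ on $\Sigma_j$. By Lemma 5.1, $\phi_0$ agrees with the function of Proposition 3.1. Thus $r_j=(\phi_{0,+}-\phi_{0,-})/\overline{\phi_{0,-}}$ is smooth, and Theorem 2.3 applies.

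Finally,
$$u_{n-2}=\sum_{a=0}^{n-1}a\,\partial_xq_a-\tfrac12|q|^2,\qquad\sum_{a=0}^{n-1}a\,\omega^{aj}=\frac n{\omega^j-1}.$$
The term $|q|^2$ tends to zero in $L^2$, so (2.9) follows from (2.6) with $k=1$. ∎

**Proposition 9.1.** *If $n=3$ and the data satisfy the solitonless and genericity assumptions of [CLW], then $L(0)$ is disconjugate.*

*Proof.* In our notation, these assumptions say that $\Delta_1$ and $\Delta_2$ have no zeros in $\bar D_j\setminus\{0\}$ and have exact order $z^{-2}$ at the origin. Hence $\phi_0$ has an asymptotic Laurent expansion at $0$ in each $\bar D_j$ [CL1]. The derivation of (2.3) and (4.2) only needs the $\Delta_k$ to be nonzero. Since $1-|r_j|^2$ is then nonzero and tends to $1$ at infinity, we have $|r_j|<1$. Also, $1-|r_j|\ge c\xi^2$ near $0$.

In $D_0$, $\phi_0$ is the Volterra solution normalized at $-\infty$. Its first three Taylor coefficients $f_0,f_1,f_2$ at $z=0$ form a basis of $\ker L(0)$. By the Frobenius factorization [Co], it suffices to show that $f_0$ and the Wronskian of $f_0,f_1$ never vanish.

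Suppose one of them vanishes at $x_0$. Then there is a real monic operator $\mathcal D$ of order $d\le1$ such that $F(z)=e^{-x_0z}(\mathcal D\phi_0)(x_0,z)$ vanishes at $0$, in $D_0$, to a finite order $k_0\ge d+1$. We have $F\sim z^d$ at infinity, and $|F_+-F_-|=|r_j||F_-|$ on $\Sigma_j$. Hence $F$ has finite orders $k_0\le k_1\le k_2$ in $D_0,D_1,D_2$.

The jump of $\arg F$ across $\Sigma_j$ is at least $-\pi/2$. If $k_j=k_{j-1}$, its limit at the origin is strictly larger, because $F_+/F_-$ tends to a nonzero point of the disk $|X-1|\le1$. So the increment of $\arg F$ along small upper semicircles, jumps included, has a lower limit strictly greater than $\pi k_0-\pi\ge\pi d$. Along large semicircles the increment tends to $\pi d$.

On any closed annulus, let $g=\ln(F_+/F_-)$, cut off outside a slightly larger annulus. By the last assertion of Lemma 5.2, $Fe^{-\mathcal Cg}$ is analytic there. By the argument principle and the symmetry $F=F^*$, the outer increment is at least the inner one. This is a contradiction. ∎

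## Appendix A. The model problem

**Lemma A.1.** *Let $0<|r_0|<1$, $\sigma=\pm1$, $y\in\mathbb R$, and $\nu=-\frac1{2\pi}\ln(1-|r_0|^2)$. Let $\delta_0(w)=(-\sigma w)^{-i\sigma\nu}$, with the principal branch. There is a bounded analytic matrix $\mathsf m_y$ on $\mathbb C\setminus\mathbb R$, of determinant one, such that*
$$\mathsf m_{y,+}=\mathsf m_{y,-}\begin{pmatrix}1-|\rho|^2&-\bar\rho\\\rho&1\end{pmatrix},\qquad\rho=r_0e^{-i(yw+\sigma w^2/2)}.$$
*As $w\to\pm i\infty$, locally uniformly in $y$,*
$$\mathsf m_y=\Big(I+\frac{\mathsf m^{(1)}}w+O(w^{-2})\Big)\operatorname{diag}(\delta_0,\delta_0^{-1}),\qquad\mathsf m^{(1)}_{12}=-i\beta_0e^{-i\sigma y^2/2},\tag{A.1}$$
*where*
$$\beta_0=\sqrt\nu\,\exp\Big(-i\arg r_0-i\sigma\big(\tfrac\pi4+\arg\Gamma(i\nu)\big)\Big).\tag{A.2}$$

*Proof.* For $\sigma=-1$ and $y=0$, this is the parabolic cylinder solution of [I, DZ1, DZ2], in the form with its jump on $\mathbb R$. There
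$$\beta_0=\frac{\sqrt{2\pi}\,e^{i\pi/4}e^{-\pi\nu/2}}{r_0\,\Gamma(-i\nu)}.$$
For $\sigma=1$, replace $r_0$ by $\bar r_0$ and take $\overline{\mathsf m_0(-\bar w)}$. For general $y$, take $Y\mathsf m_0(w+\sigma y)Y^{-1}$ with $Y=\operatorname{diag}(e^{-i\sigma y^2/4},e^{i\sigma y^2/4})$. ∎

## Appendix B. Global existence

**Lemma B.1.** *Every potential is the initial value of a Sobolev class solution. Every Sobolev class solution is bounded in each $H^s$, uniformly in $t\ge0$.*

*Proof.* Give $q$ and $\partial_x$ weight one. The coefficient of $z^{-M}$ in the formal expansion of $\ln\tau$ is the integral of a differential polynomial of weight $M+1$, and it is conserved by (1.3) [DS]. For $M=1$ it is $\|q\|_{L^2}^2/(2n)$. For $M=2s+1$ with $s$ a multiple of $n$, call it $\mathcal H_s$. By (5.2), its quadratic part is
$$\tfrac12\sum_{l=1}^{n-1}(2\sin\theta_l)^{-2s}\|\partial_x^sp_l\|_{L^2}^2.$$
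After integration by parts, a monomial of weight $2s+2$ and degree $k\ge3$ involves only derivatives of order at most $s$. The Gagliardo–Nirenberg inequalities bound its integral by
$$C(\|q\|_{L^2})\,\|\partial_x^sq\|_{L^2}^{(2s+1-k/2)/s},\tag{B.1}$$
and the exponent is less than $2$. Hence $\mathcal H_s\ge c\|\partial_x^sq\|_{L^2}^2-C$, which proves the second assertion.

For existence, add $-\epsilon(-\partial_x^2)^mq$ to the right-hand side of (1.3), which has order $m$. The resulting equation is semilinear parabolic, so it is locally solvable in $H^\infty$, and its $L^2$ norm is nonincreasing. The derivative $d\mathcal H_s/dt$ is $-\epsilon$ times the integral of a differential polynomial of weight $2(s+m)+2$ with positive definite quadratic part. By (B.1) with $s+m$ in place of $s$, we get $d\mathcal H_s/dt\le C\epsilon$. The regularized solutions are therefore global, and bounded in every $H^s$ on bounded time intervals, uniformly for $\epsilon\le1$. A subsequence converges locally smoothly as $\epsilon\to0$, and its limit is a Sobolev class solution. ∎

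## References

[BC] R. Beals and R. R. Coifman, Scattering and inverse scattering for first order systems, *Comm. Pure Appl. Math.* 37 (1984).

[BDT] R. Beals, P. Deift, and C. Tomei, *Direct and Inverse Scattering on the Line*, Amer. Math. Soc., 1988.

[BD] R. V. Bessonov and S. A. Denisov, Sobolev norms of $L^2$-solutions to NLS, arXiv:2211.07051.

[BZ] L. V. Bogdanov and V. E. Zakharov, Integrable (1+1)-dimensional systems and the Riemann problem with a shift, *Inverse Problems* 10 (1994).

[CL1] C. Charlier and J. Lenells, The "good" Boussinesq equation: a Riemann–Hilbert approach, arXiv:2003.02777.

[CL2] C. Charlier and J. Lenells, Long-time asymptotics for an integrable evolution equation with a $3\times3$ Lax pair, arXiv:2101.09742.

[CL3] C. Charlier and J. Lenells, Miura transformation for the "good" Boussinesq equation, arXiv:2301.07620.

[CLW] C. Charlier, J. Lenells, and D. Wang, The "good" Boussinesq equation: long-time asymptotics, arXiv:2003.04789.

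[Ch] X. Chen, Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS, arXiv:2608.02534.

[Co] W. A. Coppel, *Disconjugacy*, Lecture Notes in Math. 220, Springer, 1971.

[D] P. Deift, Some open problems in random matrix theory and the theory of integrable systems, *Contemp. Math.* 458 (2008).

[DZ1] P. Deift and X. Zhou, A steepest descent method for oscillatory Riemann–Hilbert problems. Asymptotics for the MKdV equation, *Ann. of Math.* 137 (1993).

[DZ2] P. Deift and X. Zhou, Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space, *Comm. Pure Appl. Math.* 56 (2003).

[DS] V. G. Drinfeld and V. V. Sokolov, Lie algebras and equations of Korteweg–de Vries type, *J. Soviet Math.* 30 (1985).

[HZ] L. Huang and L. Zhang, Higher order Airy and Painlevé asymptotics for the mKdV hierarchy, arXiv:2111.10924.

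[I] A. R. Its, Asymptotic behavior of the solutions to the nonlinear Schrödinger equation, and isomonodromic deformations of systems of linear differential equations, *Dokl. Akad. Nauk SSSR* 261 (1981).

[KW] B. A. Kupershmidt and G. Wilson, Modifying Lax equations and the second Hamiltonian structure, *Invent. Math.* 62 (1981).

[MS] J. Mallet-Paret and H. L. Smith, The Poincaré–Bendixson theorem for monotone cyclic feedback systems, *J. Dynam. Differential Equations* 2 (1990).

[TT] T. Tao and C. Thiele, Nonlinear Fourier analysis, arXiv:1201.5129.

[V] I. N. Vekua, *Generalized Analytic Functions*, Pergamon, 1962.

[WM] F. Wang and W.-X. Ma, A $\bar\partial$-steepest descent method for oscillatory Riemann–Hilbert problems, arXiv:2011.14205.

[WZ1] D.-S. Wang and X. Zhu, Long-time asymptotics of the good Boussinesq equation and its modified version: Painlevé region, arXiv:2511.13382.

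[WZ2] D.-S. Wang and X. Zhu, Long-time asymptotics of the Sawada–Kotera equation on the line, arXiv:2504.17537.

[ZM] V. E. Zakharov and S. V. Manakov, Asymptotic behavior of non-linear wave systems integrated by the inverse scattering method, *Sov. Phys. JETP* 44 (1976).
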